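# Universality and Path Regularity of the Critical 2D KPZ Process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berger et al. recently obtained the Critical 2D KPZ Process as the limit, at finitely many times, of centred log partition functions of directed polymers with Gaussian disorder. We prove that this limit is *universal*: it is the same for every i.i.d. disorder with small exponential moments. The convergence holds for whole trajectories, in the Hölder spaces $C^\alpha_t\mathcal C^{-a}_x$ with $\alpha<a/2\le 1/2$. The initial height need only be measurable: it may grow linearly and take the value $-\infty$. The regularised logarithm of the Stochastic Heat Flow converges at rate $\delta^{1/2-\epsilon}$ in every $L^p$, where the known rate was $|\log\delta|^{-1/40}$ in $L^2$. Two solutions built from the same flow differ by a Hölder continuous function.

## 1. Introduction and main results

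The Kardar–Parisi–Zhang equation
$$\partial_t h=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\beta\xi$$
is formally the logarithm of the multiplicative stochastic heat equation. In dimension two, at critical noise strength, the latter is given a meaning by the Critical 2D Stochastic Heat Flow (SHF) of Caravenna, Sun and Zygouras [CSZ23]. The SHF is a singular measure, so its logarithm must be renormalised. This was achieved in [B+26], which calls the result the *Critical 2D KPZ Process*.

The proof in [B+26] needs Gaussian disorder, both for negative moments and for covariances of logarithms. Its errors decay logarithmically, and it treats finitely many times. We give a different proof, with polynomial errors, that removes both restrictions.

### 1.1. Directed polymers and the Stochastic Heat Flow

Let $(\omega(k,z))_{k\in\mathbb Z,z\in\mathbb Z^2}$ be i.i.d. with
$$\mathbb E\omega=0,\qquad \mathbb E\omega^2=1,\qquad \lambda(\beta):=\log\mathbb Ee^{\beta\omega}<\infty\ \text{ for small }|\beta|.\tag{1.1}$$
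Let $S$ be the simple random walk on $\mathbb Z^2$. Write $q_k$ for its transition kernel, $q_k^x=q_k(\cdot-x)$, and $R_N=\sum_{k=1}^Nq_{2k}(0)=\frac1\pi\log N+O(1)$. The weights $\zeta(k,z)=e^{\beta_N\omega(k,z)-\lambda(\beta_N)}$ are tuned to the critical window
$$\sigma_N^2:=\operatorname{Var}\zeta=\frac1{R_N}\Big(1+\frac{\vartheta+o(1)}{\log N}\Big),\qquad\vartheta\in\mathbb R.\tag{1.2}$$
The partition functions are
$$Z_{a,b}(x,y)=\mathrm E_{a,x}\Big[\prod_{a<k\le b}\zeta(k,S_k)\,\mathbf 1_{S_b=y}\Big],\qquad Z_{a,b}(f,g)=\sum_{x,y}f(x)Z_{a,b}(x,y)g(y).$$

Let $\Lambda=\{z\in\mathbb Z^2:z_1+z_2\text{ even}\}$ and $[t]=2\lceil t/2\rceil$. For $x\in\mathbb R^2$, let $x_N$ be a point of $\Lambda$ nearest to $\sqrt{N/2}\,x$. The cell $\mathtt C_N(z)=\{x:x_N=z\}$ has area $4/N$, and $f_N(z)$ denotes the average of $f$ over it. We write $g_t^x=g_t(\cdot-x)$ for the standard heat kernel.

**Theorem A** ([CSZ23, Theorem 1.1], normalised as in [B+26]). *Assume (1.1)–(1.2). Jointly for finitely many $t>0$ and $f,g\in C_c(\mathbb R^2)$,*
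$$\tfrac4N Z_{0,[Nt]}(f_N,g_N)\xrightarrow{\ d\ }\mathscr Z_t(f,g):=\iint f(x)g(y)\,\mathscr Z^\vartheta_{0,t}(dx,dy).$$
*The SHF $\mathscr Z^\vartheta$ does not depend on the law of $\omega$, and $\mathbb E\mathscr Z^\vartheta_{0,t}(dx,dy)=g_t(y-x)\,dx\,dy$.*

The convention of [CSZ23] differs from ours in the last $O(1)$ time steps. By Lemma 3.1 below, the effect of this vanishes in $L^2$.

### 1.2. Main result: universality and convergence of trajectories

Let $\mathfrak I$ be the set of measurable $h_0:\mathbb R^2\to[-\infty,\infty)$ that are not a.e. equal to $-\infty$ and satisfy $h_0(x)\le C(1+|x|)$ for some $C$. For $h_0\in\mathfrak I$ and $Nt$ an even integer, set
$$\mathcal H^{(N)}_t(h_0,x)=\log Z_{0,Nt}\big((e^{h_0})_N,x_N\big)-\mathbb E\log Z_{0,Nt}(\mathbf 1,0),$$
and interpolate linearly in $t$. On any compact subset of $(0,\infty)\times\mathbb R^2$ this is finite for large $N$. The continuum counterpart is
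$$\mathscr H^{(\delta)}_t(h_0,x)=\log\mathscr Z_{t-\delta}(e^{h_0},g^x_\delta)-\mathbb E\log\mathscr Z_{t-\delta}(\mathbf 1,g^0_\delta).$$
We use the Hölder–Besov norm $\|F\|_{\mathcal C^{-a}}=\sup_{0<r\le1}r^{a/2}\|g_r*F\|_\infty$.

**Theorem 1.1 (Universality of the Critical 2D KPZ Process).** *Fix $\vartheta\in\mathbb R$. For each $h_0\in\mathfrak I$ there is a distribution-valued process $(\mathscr H_t(h_0))_{t>0}$, measurable with respect to the SHF, with the following properties. Let $0<\alpha<a/2\le1/2$, $p\ge1$, $\chi\in C_c^\infty(\mathbb R^2)$, and let $I\subset(0,\infty)$ be a compact interval.*

1. *Almost surely, $\chi\mathscr H(h_0)\in C^\alpha(I;\mathcal C^{-a})$, and its norm has all moments.*
2. *For all small $\delta$,*
$$\sup_{t\in I}\ \mathbb E\Big[\big\|\chi\big(\mathscr H^{(\delta)}_t(h_0)-\mathscr H_t(h_0)\big)\big\|^p_{\mathcal C^{-a}}\Big]^{1/p}\le C\delta^\alpha .$$
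3. *For every disorder satisfying (1.1)–(1.2), jointly for finitely many $h_0\in\mathfrak I$,*
$$\chi\mathcal H^{(N)}(h_0)\xrightarrow[N\to\infty]{d}\chi\mathscr H(h_0)\quad\text{in }C^\alpha(I;\mathcal C^{-a}).$$

The main theorem of [B+26] treats Gaussian $\omega$, bounded continuous $h_0$ and finitely many times, in $H^{-a}_{\rm loc}$. It is contained in Theorem 1.1, because $\mathcal C^{-a'}_{\rm loc}\subset H^{-a}_{\rm loc}$ for $a'<a$. The two limits coincide, since both are limits of $\mathscr H^{(\delta)}$. In particular, the non-Gaussian field with $\log\log$ covariance found there is the scaling limit for every disorder in (1.1). Taking $a=1$ in item 2 gives the rate $\delta^{1/2-\epsilon}$ against test functions.

The singular part of the process does not depend on the initial condition.

**Theorem 1.2 (Dependence on the initial condition).** *For $h_0\in\mathfrak I$, almost surely $\mathscr H_t(h_0)=\mathscr H_t(\mathbf 0)+\mathscr G_t$ for all $t>0$, where $\mathscr G$ is a random function on $(0,\infty)\times\mathbb R^2$. It is locally Hölder continuous with every exponent below $1/2$ in $t$ and below $1$ in $x$.*

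Point masses as initial data and the endpoint $t=0$ are not covered. We do not prove that the exponents are optimal.

### 1.3. Relation to earlier work

We take from [B+26] the regularisation $\mathscr H^{(\delta)}$ and the plan of proving that it is Cauchy by an estimate on the lattice. No estimate of that paper is used. Spatial averaging of local contributions goes back to [CSZ20]. Geometric time scales were used at criticality by Gu and Tsai [GT26]. Universality of the SHF itself is proved in [CSZ23] and extended in [DHP26]; these results give no control of the logarithm near zero.

For Gaussian disorder, negative moments were obtained by Liu and Xie [LX26] from Chen's convexity theorem [Che]. They raise the non-Gaussian case as a question in their Remark 1.3. We transfer a truncated form of their bound by a one-sided version of Lindeberg's replacement method.

Our other main estimate concerns a $2\times2$ determinant of partition functions. The closest result is due to Cosco, Nakajima and Zeitouni [CNZ26, Section 4]. For Gaussian disorder, they bound the moments of $Z_t(x)Z_s(y)-Z_t(y)Z_s(x)$ by swapping paths. Their decay is polynomial, with a prefactor $e^{C(\log\log N)^2}$. We need a bound that is uniform in $N$ at macroscopic scales, and we obtain it by an iteration modelled on Schauder theory.

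The collision expansion in Section 3 follows [CSZ19, GQT21, CSZ23]. The use of "long jumps" to sum it comes from [CSZ19, CZ23]. We give a full proof, since we need a weighted form for non-identically distributed weights.

**Notational conventions.** The norm $\|\cdot\|_{L^p}$ refers to the disorder, and $\|\cdot\|_p$ to functions on $\mathbb R^2$. We write $\sigma=\sigma_N$ and always take $N$ large. Constants $c,C$ may depend on $\vartheta$, the law of $\omega$, and fixed parameters and exponents. They never depend on $N$ or on the lattice scales.

## 2. Strategy of the proof and organisation of the paper

### 2.1. Notation

It is convenient to run the polymer backwards. Set
$$Y_{a,b}(x,y)=\mathrm E_{a,x}\Big[\prod_{a\le k<b}\zeta(k,S_k)\,\mathbf 1_{S_b=y}\Big].$$
Relabelling the weights by $k\mapsto n-k$ turns $Z_{n-b,n-a}(y,x)$ into $Y_{a,b}(x,y)$, simultaneously for all arguments. As matrices, $Y_{a,c}=Y_{a,b}Y_{b,c}$, with independent factors.

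Fix $T,A\ge1$. In the statements below, $m$ and $n$ are even and
$$2\le m\le N/2,\qquad 8m\le n\le TN,\qquad\delta:=m/N .$$

**Definition 2.1.** An *$m$-probe* is a triple $\pi=(a,r,y)$ with $a,r$ even, $y\in\Lambda$, and
$$0\le a\le2m,\qquad m/2\le r+1\le m+1,\qquad|y|\le\sqrt m .$$
We write $Y_b(\pi,f)=Y_{a,b}(q_r^y,f)$ and $\pi+z=(a,r,y+z)$.

A *target at scale $n$* is a pair $(b,f)$ with $b\in[n/2,n]$ even and $0\le f(z)\le Ae^{A|z|/\sqrt n}$, such that $\mathbb EY_b(\pi,f\wedge1)\ge1/A$ for every $m$-probe $\pi$.

The function $f=\mathbf 1$ always gives a target. For $m=2$, a probe may have $r=0$, which is a point start.

### 2.2. The key estimates

The first estimate shows that a partition function is very unlikely to be polynomially small.

**Proposition 2.2 (Lower tails).** *Let $Y=Y_b(\pi,f)$ for an $m$-probe and a target at scale $n$. For all $p,\kappa\ge1$ and $0<\epsilon\le1/8$,*
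$$\mathbb E\big[(Y+N^{-1/8})^{-p}\big]\le C\delta^{-\epsilon},\tag{2.1}$$
$$\mathbb P(Y<\delta^\epsilon)\le C\delta^\kappa,\qquad\|\log(Y\vee\delta^\epsilon)-\log Y\|_{L^p}\le C\delta^\kappa,\qquad\|\log Y\|_{L^p}\le C\log\tfrac1\delta .\tag{2.2}$$

The second shows that the polymer forgets how it started, up to a scalar factor.

**Proposition 2.3 (Loss of memory).** *Let $\pi,\pi'$ be $m$-probes and $(b,f),(b',f')$ targets at scale $n$. For all $p\ge1$ and $0<\epsilon<1/2$,*
$$\big\|Y_b(\pi,f)Y_{b'}(\pi',f')-Y_b(\pi',f)Y_{b'}(\pi,f')\big\|_{L^p}\le C(m/n)^{1/2-\epsilon}.$$

Together they control cross-ratios.

**Corollary 2.4.** *In the same setting, for every $\epsilon>0$,*
$$\Big\|\log\frac{Y_b(\pi,f)\,Y_{b'}(\pi',f')}{Y_b(\pi',f)\,Y_{b'}(\pi,f')}\Big\|_{L^p}\le C\delta^{-\epsilon}(m/n)^{1/2}.$$

**Proof.** Let $\epsilon$ be small. If all four factors are at least $\delta^\epsilon$, the logarithm is at most $\delta^{-2\epsilon}$ times the determinant, in absolute value. By (2.2) and Cauchy–Schwarz, the complementary event contributes at most $C\delta$. Now use $m/n\ge\delta/T$ and rename $\epsilon$. ∎

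The scalar factor is nearly local in space, so it averages out. Put $[\varphi]_\gamma=\|\varphi\|_1^{1-\gamma}\|\varphi\|_2^\gamma$.

**Proposition 2.5 (Smoothing).** *For $m$-probes $\pi,\pi'$, let*
$$X(x)=\log Y_n(\pi+x_N,\mathbf 1)-\log Y_n(\pi'+x_N,\mathbf 1).$$
*For $p\ge1$, $\epsilon>0$, $0<\gamma\le1$, and $\varphi\in L^2$ supported in a fixed ball,*
$$\|\langle X-\mathbb EX,\varphi\rangle\|_{L^p}\le C\delta^{\gamma/2-\epsilon}[\varphi]_\gamma .$$

Halving $m$ repeatedly removes the regularisation at a summable cost. Shifting the probe in time gives the time increments.

### 2.3. Organisation

Section 3 proves the replica bounds on which everything else rests. Sections 4, 5 and 6 prove Propositions 2.3, 2.2 and 2.5, in that order. Section 7 deduces the theorems.

## 3. Replica estimates

### 3.1. Preliminaries

Let $\mathsf g_k(z)=(1+k)^{-1}e^{-c|z|^2/(1+k)}$, where $c>0$ may decrease from line to line. We use the standard bounds [HS93, Theorem 5.1]
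$$q_k\le C\mathsf g_k,\qquad|q_k(z)-q_k(z')|\le C\frac{|z-z'|}{\sqrt k}\big(\mathsf g_k(z)+\mathsf g_k(z')\big),\tag{3.1}$$
the second for even $k\ge2$ and $z,z'\in\Lambda$.

Fix $h\ge2$, $s\in(0,1)$ and $K\ge0$. For $\mathbf x\in(\mathbb Z^2)^h$ and $n\ge1$, define
$$\phi_n(\mathbf x)=1+\sum_{i<j}\Big(\frac n{1+|x_i-x_j|^2}\Big)^s,\qquad W_n(\mathbf x)=\phi_n(\mathbf x)\,e^{K\sum_j|x_j|/\sqrt n}.$$
Then
$$W_{n'}\le(n'/n)^sW_n\quad\text{for }n\le n'.\tag{3.2}$$
For $0\le\ell\le n$ we have $\sum_z\mathsf g_\ell(z)e^{K|z|/\sqrt n}\le C$ and
$$\sum_z\mathsf g_\ell(z)\,e^{K|z|/\sqrt n}\,(1+|z+d|^2)^{-s}\le C(1+\ell+|d|^2)^{-s}.\tag{3.3}$$
Indeed, the exponential is absorbed by decreasing $c$, and the case $|d|^2\le1+\ell$ is direct. Otherwise split the sum at $|z+d|=|d|/2$, and use $\mathsf g_\ell(z)\le C|d|^{-2}$ on the inner part.

Let $Q_\ell$ be the $\ell$-step kernel of $h$ independent walks. By (3.3), $Q_\ell W_n\le CW_n$ for $\ell\le n$.

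Call an environment *admissible* if its weights are independent, positive and of mean one, with
$$\operatorname{Var}\zeta\le\hat\sigma^2:=\sigma^2\Big(1+\frac1{\log N}\Big),\qquad\mathbb E|\zeta-1|^j\le C_j\sigma^j\quad(j\ge3).$$
They need not be identically distributed. The weights of (1.1)–(1.2) are admissible.

For a pair $e=\{i,j\}$, let $\mathbf 1_e=\mathbf 1_{x_i=x_j}$. Since $1\le\mathbb E\zeta^j\le1+\binom j2\hat\sigma^2+C\sigma^3\mathbf 1_{j\ge3}$, we have
$$1\le\mathbb E\prod_j\zeta(k,x_j)\le1+V(\mathbf x),\qquad V=\hat\sigma^2\sum_e\mathbf 1_e+\tau^2\sum_{\{e,e'\},\,e\ne e'}\mathbf 1_e\mathbf 1_{e'},$$
where $\tau=C\sigma^{3/2}$. Define
$$\mathcal T_\ell(\mathbf x,\mathbf y)=\mathrm E_{\mathbf x}\Big[\prod_{k=0}^\ell\big(1+V(\mathbf S_k)\big)\mathbf 1_{\mathbf S_\ell=\mathbf y}\Big].$$
This kernel is symmetric, and $\mathcal T_{\ell+\ell'}\le\mathcal T_\ell\mathcal T_{\ell'}$ entrywise. The moment kernel $M_{a,b}=\mathbb E[Y_{a,b}^{\otimes h}]$ of any admissible environment satisfies
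$$Q_{b-a}\le M_{a,b}\le\mathcal T_{b-a}.\tag{3.4}$$

### 3.2. The interaction is small at short times

**Lemma 3.1.** *For every $\eta>0$ there is $\theta_0>0$ such that*
$$(\mathcal T_\ell-Q_\ell)W_n\le\eta W_n\qquad\text{for }0\le\ell\le n\wedge\theta_0N.$$
*Moreover, $\mathcal T_\ell W_n\le CW_n$ for $0\le\ell\le n\wedge TN$.*

**Proof.** The second claim follows from the first by cutting $\ell$ into boundedly many pieces.

*Step 1: removing the exponential weight.* We have $e^{K|z|/\sqrt n}\le\sum_\lambda e^{\lambda\cdot z}$, where $\lambda$ runs over $\{\pm K/\sqrt n\}^2$. Let $\mathrm E^{\boldsymbol\lambda}$ be the expectation under which the steps of walk $j$ are tilted by $\lambda_j$. The normalising constants up to time $\ell$ lie in $[1,C]$. It therefore suffices to bound
$$\Sigma:=\mathrm E^{\boldsymbol\lambda}_{\mathbf x}\Big[\Big(\prod_{k=0}^\ell(1+V(\mathbf S_k))-1\Big)\phi_n(\mathbf S_\ell)\Big]$$
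by a small multiple of $\phi_n(\mathbf x)$.

The tilted kernels are still at most $C\mathsf g_k$ for $k\le\ell$. Two tilted walks started together coincide after $k$ steps with probability at most
$$\sum_zq_k(z)^2e^{(\lambda_i+\lambda_j)\cdot z}\le q_{2k}(0)\,e^{Ck/n}.\tag{3.5}$$
To see this, note that $q_k^2/q_{2k}(0)$ is the law of the midpoint of a bridge. In the coordinates $z_1\pm z_2$, its components are independent sums of $k$ signs drawn without replacement from a balanced urn. Their exponential moments are at most those for sampling with replacement [Hoe63, Theorem 4].

*Step 2: blocks.* Expand the product in $\Sigma$. Each term marks a nonempty set of times. A marked time carries either one pair, with weight $\hat\sigma^2$, or two pairs, with weight $\tau^2$. Read the marks chronologically and cut them into blocks, each labelled by a pair:

- A maximal run of successive marks carrying the same single pair is one block.
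- A mark carrying two pairs gives two blocks, each of length zero and weight $\tau$. They are ordered so that the label of the first differs from that of the preceding block.

Suppose there are $k$ blocks. Let block $i$ have label $e_i$, first time $a_i$ and last time $b_i$. Put $b_0=0$, $u_i=a_i-b_{i-1}$ and $v_i=b_i-a_i$.

For $i\ge2$, either $e_i\ne e_{i-1}$, or block $i-1$ is the second half of a double mark, in which case $u_{i-1}=0$. In both cases, one walk of $e_i$ has no mark in earlier blocks after time $a_i-u_i-u_{i-1}$.

Let $\mathcal G_i$ be generated by each walk up to its own last mark in the first $i$ blocks (up to time $0$ if it has none). The constraints of those blocks are $\mathcal G_i$-measurable, and the remaining increments are independent of $\mathcal G_i$. This gives the following bounds.

- The collision at $a_1$ has probability at most $C\mathsf g_{u_1}(x_j-x_{j'})$, where $e_1=\{j,j'\}$.
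- For $i\ge2$, the collision at $a_i$ has probability at most $C/(1+u_i+u_{i-1})$, given $\mathcal G_{i-1}$.
- Each later collision within a block is bounded by (3.5). The exponential factors multiply to at most $e^C$ over the whole term.
- By (3.3), $\mathrm E^{\boldsymbol\lambda}[\phi_n(\mathbf S_\ell)\mid\mathcal G_k]\le C\big(n/(1+\ell-b_k)\big)^s$.

Summing over the labels and the interiors of the blocks, we get
$$\Sigma\le\sum_{k\ge1}C^k\sum_{j<j'}\sum_{u,v}\mathsf g_{u_1}(x_j-x_{j'})\,U(v_1)\prod_{i=2}^k\frac{U(v_i)}{1+u_i+u_{i-1}}\Big(\frac n{1+\ell-b_k}\Big)^s.\tag{3.6}$$
Here $u_i,v_i\ge0$, $b_k=\sum_i(u_i+v_i)\le\ell$, and
$$U(v)=\tau\mathbf 1_{v=0}+\sum_{j\ge0}\hat\sigma^{2(j+1)}\sum_{\substack{d_1,\dots,d_j\ge1\\d_1+\dots+d_j=v}}\ \prod_{i=1}^jq_{2d_i}(0).$$

Put $\varepsilon=(\hat\sigma^{-2}-R_\ell)^{-1}+\tau$. By (1.2), $\hat\sigma^{-2}-R_\ell\ge\frac1\pi\log(1/\theta_0)-C$. So $\varepsilon$ is as small as we wish when $\theta_0$ is small and $N$ is large. We have
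$$\sum_{v\le\ell}U(v)\le\varepsilon,\qquad vU(v)\le C\sum_{j\ge1}j\hat\sigma^{2(j+1)}R_\ell^{j-1}\le C\varepsilon^2\quad(v\le\ell).\tag{3.7}$$
The first bound is a geometric series. For the second, write $v=\sum_id_i$ and use $d\,q_{2d}(0)\le C$.

*Step 3: summation.* For $0\le u,t\le\ell$, let $\Phi(u,t)=\big(\frac{1+\ell}{1+u}\big)^s\big(\frac n{1+t}\big)^s$. Then
$$\sum_{v\le t}U(v)\Phi(u,t-v)\le C\varepsilon\,\Phi(u,t),\qquad\sum_{u'\le t}\frac{\Phi(u',t-u')}{1+u+u'}\le C\,\Phi(u,t).\tag{3.8}$$
For the first inequality, use the two bounds of (3.7) on $v\le t/2$ and $v>t/2$ respectively. For the second, the range $u'\le t/2$ is handled by
$$\sum_{u'\ge0}\frac{(1+u')^{-s}}{1+u+u'}\le C(1+u)^{-s},$$
and the range $u'>t/2$ by $(1+t)^{1-s}/(1+u+t)\le(1+u)^{-s}$.

Bound the last factor of (3.6) by $\Phi(u_k,\ell-b_k)$. Apply (3.8) to $v_k,u_k,\dots,u_2,v_1$ in turn. With $d=x_j-x_{j'}$, what remains is $(C\varepsilon)^k$ times
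$$\sum_{u\le\ell}\mathsf g_u(d)\,\Phi(u,\ell-u)\le Cn^s\sum_{u\ge0}\frac{e^{-c|d|^2/(1+u)}}{(1+u)^{1+s}}+Cn^s\,\frac{e^{-c|d|^2/(1+\ell)}}{(1+\ell)^s}\le C\Big(\frac n{1+|d|^2}\Big)^s,$$
where we split the sum at $u=\ell/2$. Hence $\Sigma\le\sum_{k\ge1}(C\varepsilon)^k\phi_n(\mathbf x)$, which proves the lemma. ∎

### 3.3. A pointwise bound

**Lemma 3.2.** *For $1\le\ell\le TN$, we have $\mathcal T_\ell(\mathbf x,\mathbf y)\le C\ell^{-h}\phi_\ell(\mathbf x)\phi_\ell(\mathbf y)$.*

**Proof.** Let $B_\ell<\infty$ be the best constant at time $\ell$, so that $B_1\le C$. For $\ell\ge2$, put $\ell_1=\lfloor\ell/2\rfloor$ and $\ell_2=\ell-\ell_1$. Then
$$\mathcal T_\ell\le Q_{\ell_1}\mathcal T_{\ell_2}+(\mathcal T_{\ell_1}-Q_{\ell_1})\mathcal T_{\ell_2}.$$
Apply Lemma 3.1 with $K=0$ and $\eta=2^{-h-1}$. By symmetry of $\mathcal T_{\ell_2}$, the first term is at most $C\ell^{-h}(\mathcal T_{\ell_2}\mathbf 1)(\mathbf y)\le C\ell^{-h}\phi_\ell(\mathbf y)$. If $\ell\le\theta_0N$, the second is at most $\frac12B_{\ell_2}\ell^{-h}\phi_\ell(\mathbf x)\phi_\ell(\mathbf y)$.

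Thus $B_\ell\le C+\frac12B_{\ell_2}$, and $B_\ell$ is bounded for $\ell\le\theta_0N$. For larger $\ell$ the same argument gives $B_\ell\le C+CB_{\ell_2}$, which is needed only boundedly many times. ∎

## 4. Loss of memory: proof of Proposition 2.3

It suffices to take $p=h$ even. We use Section 3 with $s=1/2$ and $K=A$, for $h$ and for $2h$ replicas. In the latter case the coordinates are $\mathbf x=(x_1,x_1',\dots,x_h,x_h')$.

For a signed measure $\Gamma$ on $\Lambda^{2h}$, put $\|\Gamma\|_k=\sum_{\mathbf x}|\Gamma(\mathbf x)|W_k(\mathbf x)$. Call $\Gamma$ *antisymmetric* if it changes sign under each swap $x_i\leftrightarrow x_i'$. The kernels $M_{a,b}$ commute with permutations of the replicas, so they preserve antisymmetry.

*Step 1: replica representation.* Write $\pi=(a,r,y)$ and $\pi'=(a',r',y')$. Exchanging the probes or the targets only changes the sign of the determinant $D$. We may thus assume $a\le a'$ and $b\le b'$. Put
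$$\nu=q_r^yY_{a,a'},\qquad\nu'=q_{r'}^{y'},\qquad\tilde f=Y_{b,b'}f'.$$
Independence of the three time intervals gives
$$\mathbb ED^h=\langle\Gamma_0M_{a',b},\Psi\rangle,\qquad\Gamma_0=\mathbb E\big[(\nu\otimes\nu'-\nu'\otimes\nu)^{\otimes h}\big],\qquad\Psi=\mathbb E\big[(f\otimes\tilde f)^{\otimes h}\big].$$
The measure $\Gamma_0$ is antisymmetric. Lemma 3.1, applied to the $h$ copies of $\tilde f$, gives $0\le\Psi\le CW_n$. Moreover,
$$\|\Gamma_0\|_m\le2^h\big\langle\mathbb E[\nu^{\otimes h}]\otimes\nu'^{\otimes h},W_m\big\rangle\le C\big\langle\mathbb E[\nu^{\otimes h}],W_m\big\rangle\le C\big\langle(q_r^y)^{\otimes h},W_m\big\rangle\le C.$$
The second and fourth inequalities use (3.3), since $1+r\asymp1+r'\asymp m$ and $|y|,|y'|\le\sqrt m$. The third uses Lemma 3.1 twice, since $a'-a\le2m$.

*Step 2: the free evolution contracts.* Let $\Gamma$ be antisymmetric and let $\ell=\rho k$, with $k\ge2$ even and $\rho\ge16$ an integer. Then
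$$(\Gamma Q_\ell)(\mathbf y)=2^{-h}\sum_{\mathbf x}\Gamma(\mathbf x)\prod_{i=1}^h\big[q_\ell(y_i-x_i)q_\ell(y_i'-x_i')-q_\ell(y_i-x_i')q_\ell(y_i'-x_i)\big].$$
By (3.1), the absolute value of the $i$-th bracket is at most
$$C\frac{|x_i-x_i'|}{\sqrt\ell}\big(\mathsf g_\ell(y_i-x_i)+\mathsf g_\ell(y_i-x_i')\big)\big(\mathsf g_\ell(y_i'-x_i)+\mathsf g_\ell(y_i'-x_i')\big).$$
Summing against $W_\ell(\mathbf y)$ and using (3.3), we obtain
$$\|\Gamma Q_\ell\|_\ell\le C\sum_{\mathbf x}|\Gamma(\mathbf x)|\prod_i\frac{|x_i-x_i'|}{\sqrt\ell}\,e^{2A(|x_i|+|x_i'|)/\sqrt\ell}\le C_0\,\rho^{-h/2}\|\Gamma\|_k .$$
The constant $C_0$ does not depend on $\rho$. The last step uses $2/\sqrt\ell\le1/(2\sqrt k)$ and $t\le2e^{At/2}$.

*Step 3: iteration.* Fix $\rho$ with $\rho^{h\epsilon}\ge2C_0$. Take $\theta_0$ from Lemma 3.1 with $\eta=C_0\rho^{-h/2-s}$. If $\ell=\rho k\le\theta_0N$, then (3.2), (3.4) and Step 2 give, for any time $t$,
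$$\|\Gamma M_{t,t+\ell}\|_\ell\le\|\Gamma Q_\ell\|_\ell+\eta\|\Gamma\|_\ell\le2C_0\rho^{-h/2}\|\Gamma\|_k\le\rho^{-h(1/2-\epsilon)}\|\Gamma\|_k .$$

Let $j\ge0$ be the largest integer with $\rho^jm\le(n/8)\wedge\theta_0N$, or $j=0$ if there is none. Then $cn\le\rho^jm\le n$. Starting from $\Gamma_0$ at time $a'$, apply the last display with $k=m,\rho m,\dots,\rho^{j-1}m$. This uses a total time of at most $n/4\le b-a'$. It produces a measure $\Gamma_j$ with
$$\|\Gamma_j\|_{\rho^jm}\le C\rho^{-jh(1/2-\epsilon)}\le C(m/n)^{h(1/2-\epsilon)}.$$
For the remaining time up to $b$, use the second claim of Lemma 3.1. With (3.2) and $\Psi\le CW_n$, this yields
$$\mathbb ED^h\le C\|\Gamma_j\|_n\le C(m/n)^{h(1/2-\epsilon)}.\qquad∎$$

## 5. Lower tails: proof of Proposition 2.2

We use the following consequence of Gaussian convexity.

**Theorem B** ([Che, Theorem 1], [LX26, Theorem 1.1]). *Let $F$ be a convex function of a finite-dimensional Gaussian vector, with $\mathbb Ee^{tF}<\infty$ for all $t>0$ and $\mathbb Ee^F=1$. Then $\mathbb Ee^{-pF}\le(\mathbb Ee^{2F})^{p(p+1)/2}$ for all $p>0$.*

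We compare the given weights with log-normal weights of slightly larger variance. The extra variance dominates the third-order error at every site that is not too heavily used by the polymer.

All the bounds except the last one in (2.2) are monotone in $f$. Until the final paragraph we therefore replace $f$ by $f\wedge1$, so that $1/A\le\mathbb EY\le1$. Write $\pi=(a,r,y)$, $\iota=N^{-1/8}$ and $\psi(t)=(t+\iota)^{-p}$.

### 5.1. Replacing one weight

The variable $Y$ depends on at most $CN^3$ sites $v=(k,z)$. Let $Y^0$ be its value when $\zeta(v)$ is set to one. Let $Y^v\le Y^0$ be the contribution to $Y^0$ of the paths through $v$. With $\xi=\zeta(v)-1$,
$$\psi(Y)=\psi(Y^0)(1+\mu\xi)^{-p},\qquad\mu=\frac{Y^v}{Y^0+\iota}\in[0,1],$$
and $(Y^0,\mu)$ is independent of $\xi$.

Suppose that $\zeta(v)$ is an original weight, or a mean-one log-normal weight of variance at most $\frac32\sigma^2$. By (1.1), $\mathbb E[|\xi|^3(1+\zeta^{-p-3})]\le C\sigma^3$. Since $1+t\xi\ge1\wedge\zeta$ for $t\in[0,1]$, Taylor's formula gives, uniformly in deterministic $\mu\in[0,1]$,
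$$\mathbb E(1+\mu\xi)^{-p}=1+c_p\mu^2\operatorname{Var}\xi+O(\mu^3\sigma^3),\qquad c_p=\tfrac{p(p+1)}2.$$
Replacing an original weight by a log-normal one of variance $\sigma'^2$ therefore lowers $\mathbb E\psi(Y)$ by at most
$$\mathbb E\Big[\psi(Y^0)\,\mu^2\big(C\mu\sigma^3-c_p(\sigma'^2-\sigma^2)\big)\Big].\tag{5.1}$$

Call $v=(k,z)$ *late* if $r+k-a\ge\sqrt N$, and *early* otherwise.

### 5.2. Late sites

First replace the late weights one at a time, with $\sigma'^2=\hat\sigma^2$. Every intermediate environment is admissible. Since $\hat\sigma^2-\sigma^2\ge c\sigma^4$, the bracket in (5.1) is nonpositive unless $\mu>c'\sigma$. Hence, for any integer $h\ge2$, (5.1) is at most
$$C\iota^{-p}\,\mathbb P(\mu>c'\sigma)\le C\iota^{-p}(\sigma\iota)^{-h}\,\mathbb E[(Y^v)^h].$$

The variable $Y^v$ is a product of independent factors:
$$Y^v=Y_{a,k}(q_r^y,z)\cdot\sum_{z'}q_1(z'-z)Y_{k+1,b}(z',f).$$
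Use Section 3 with $s=1/4$ and $K=0$. By Lemma 3.1, the second factor has $h$-th moment at most $CN^{1/4}$. For the first factor there are two cases.

- If $k-a\ge\sqrt N/2$, Lemma 3.2 bounds its $h$-th moment by $CN^{1/2-h/2}$.
- Otherwise $r\ge\sqrt N/2$. Then $q_r\le C/r$, the symmetry of $\mathcal T$ and Lemma 3.1 give the bound $CN^{1/4-h/2}$.

So $\mathbb E[(Y^v)^h]\le CN^{1-h/2}$. The total loss over the late sites is at most $C\sigma^{-h}N^{4+p/8-3h/8}$. This is at most $1$ once $h$ is fixed large enough.

### 5.3. Early sites

Next replace the early weights, with $\sigma'^2=\frac32\sigma^2$. For large $N$, the bracket in (5.1) is now negative for all $\mu\in[0,1]$, so nothing is lost. Call the resulting partition function $Y^G$. We have shown that
$$\mathbb E\psi(Y)\le1+\mathbb E[(Y^G)^{-p}].$$

The function $\log Y^G$ is convex in the underlying Gaussian variables, being the logarithm of a positive combination of exponentials of linear forms. Also $\mathbb EY^G=\mathbb EY\ge1/A$. Theorem B, applied to $\log(Y^G/\mathbb EY^G)$, gives
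$$\mathbb E[(Y^G)^{-p}]\le C\,\mathbb E[(Y^G)^2]^{c_p}.$$

We claim that $\mathbb E[(Y^G)^2]\le C\delta^{-2s}$ for every $s\in(0,1)$. If $r\ge\sqrt N$, there are no early sites. Lemma 3.1 and (3.3) then give the bound $C(n/r)^s\le C\delta^{-s}$.

If $r<\sqrt N$, then $m\le4\sqrt N$, so $N\le16\delta^{-2}$. By the Markov property and Lemma 3.1, the late times contribute a factor of at most $CN^s$. Expanding over the collision times of two walks, the early times contribute at most
$$\frac{1+\frac32\sigma^2}{1-\frac32\sigma^2R_{\lceil\sqrt N\rceil}}\le C,$$
because $\sigma^2R_{\lceil\sqrt N\rceil}\to1/2$. This proves the claim. Choosing $s$ small gives (2.1).

### 5.4. Logarithmic moments

By (2.1) and Markov's inequality, $\mathbb P(Y<t)\le C_{p'}\,t^{p'}\delta^{-1}$ for every $p'\ge1$ and $t\ge\iota$. Taking $t=\delta^\epsilon\ge\iota$ proves the first bound in (2.2). Taking $t=\iota$ shows that $\mathbb P(Y<\iota)$ decays faster than any power of $N$.

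Let $L=\log(Y\vee\delta^\epsilon)-\log Y$. On $\{Y\ge\iota\}$ we have $L^p\le C\delta^{\epsilon p'}(Y+\iota)^{-p'}$, so (2.1) applies. On $\{Y<\iota\}$ we use a crude bound. Jensen's inequality, under the walk law reweighted by $f$, gives
$$\log Y\ge\log\mathbb EY+\widetilde{\mathrm E}\sum_{a\le k<b}\log\zeta(k,S_k).$$
Hence $\|L\|_{L^{2p}}\le CN$. Cauchy–Schwarz and $1/N\le\delta$ now give the second bound in (2.2).

Finally, return to the original $f$. Since $\mathbb EY\le C$, we have $\|(\log Y)_+\|_{L^p}\le C$. Also $(\log Y)_-\le\epsilon\log(1/\delta)+L$. This gives the third bound. ∎

## 6. Spatial averaging: proof of Proposition 2.5

We may assume that $p\ge2$ and that $\epsilon$ is small. By (2.2),
$$\|\langle X-\mathbb EX,\varphi\rangle\|_{L^p}\le C\log(1/\delta)\,\|\varphi\|_1.$$
It is thus enough to treat $\gamma=1$, and then take a weighted geometric mean of the two bounds.

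*Step 1: telescoping in the horizon.* Put $n_0=n$ and $n_{i+1}=2\lceil n_i/4\rceil$. Stop at the last index $J$ with $n_J\ge8m$. Then $n_J<16m$ and $J\le C\log(1/\delta)$. For $z\in\Lambda$, set
$$X_i(z)=\log\frac{Y_{n_i}(\pi+z,\mathbf 1)}{Y_{n_i}(\pi'+z,\mathbf 1)},\qquad\Xi_i=X_i-X_{i+1}\ \ (i<J),\qquad\Xi_J=X_J.$$
Then $X(x)=\sum_{i\le J}\Xi_i(x_N)$. Corollary 2.4 for $i<J$, and (2.2) for $i=J$, give
$$\|\Xi_i(z)\|_{L^p}\le C\delta^{-\epsilon}(m/n_i)^{1/2}.\tag{6.1}$$

*Step 2: localisation.* Let $d_i=\delta^{-\epsilon}\sqrt{n_i}$. For each partition function $Y$ in $\Xi_i(z)$, let $\widetilde Y$ be its restriction to paths that stay within distance $2d_i$ of $z$. The maximal inequality for the walk gives $\mathbb E[Y-\widetilde Y]\le Ce^{-c\delta^{-2\epsilon}}$. Moreover,
$$0\le\log(Y\vee\delta^\epsilon)-\log(\widetilde Y\vee\delta^\epsilon)\le\log\big(1+\delta^{-\epsilon}(Y-\widetilde Y)\big),$$
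and $(\log(1+t))^p\le Ct$ for $t\ge0$.

Define $\widetilde\Xi_i(z)$ by replacing each $\log Y$ with $\log(\widetilde Y\vee\delta^\epsilon)$. By the above and (2.2),
$$\|\Xi_i(z)-\widetilde\Xi_i(z)\|_{L^p}\le C\delta.$$
So $\widetilde\Xi_i(z)$ also satisfies (6.1). It depends only on the weights within distance $2d_i$ of $z$.

*Step 3: averaging.* Let $w(z)=\int_{\mathtt C_N(z)}\varphi$. Tile $\Lambda$ by squares $B$ of side $5d_i$, and divide them into four classes according to the parities of their two indices. Within one class, the sums $\sum_{z\in B}w(z)\widetilde\Xi_i(z)$ are independent. By Cauchy–Schwarz,
$$\sum_B\Big(\sum_{z\in B}|w(z)|\Big)^2\le C\frac{d_i^2}N\|\varphi\|_2^2.$$
For independent centred variables, the Marcinkiewicz–Zygmund inequality gives $\|\sum_B\xi_B\|_{L^p}^2\le C\sum_B\|\xi_B\|_{L^p}^2$. Therefore
$$\Big\|\sum_zw(z)\big(\widetilde\Xi_i(z)-\mathbb E\widetilde\Xi_i(z)\big)\Big\|_{L^p}\le C\frac{d_i}{\sqrt N}\,\delta^{-\epsilon}\Big(\frac m{n_i}\Big)^{1/2}\|\varphi\|_2=C\delta^{1/2-2\epsilon}\|\varphi\|_2.$$
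Restoring $\Xi_i$ costs at most $C\delta\|\varphi\|_1\le C\delta\|\varphi\|_2$. Summing over $i\le J$ and renaming $\epsilon$ completes the proof. ∎

## 7. Convergence: proofs of Theorems 1.1 and 1.2

Fix $h_0\in\mathfrak I$ and a ball $\mathsf B$ containing the support of $\chi$. Enlarging $I$ if necessary, write $I=[t_0,t_1]$ with $t_0\le1$. Put $T=t_1+1$ and $f=(e^{h_0})_N$.

In this section, $n,n'\in[t_0N/2,TN]$ and $m,m'\in[0,t_0N/16]$ are even integers. Define
$$F_{n,m}(x)=\log Z_{0,n-m}(\mathbf 1,q_m^{x_N})-\mathbb E\log Z_{0,n-m}(\mathbf 1,q_m^0),$$
$$G_{n,m}(x)=\log\frac{Z_{0,n-m}(f,q_m^{x_N})}{Z_{0,n-m}(\mathbf 1,q_m^{x_N})},\qquad H_{n,m}=F_{n,m}+G_{n,m}.$$
Thus $H_{n,0}=\mathcal H^{(N)}_{n/N}(h_0)$.

### 7.1. Uniform estimates on the lattice

**Lemma 7.1.** *Let $p\ge1$, $0<2\epsilon<\gamma\le1$ and $\Delta=(|n-n'|+m+m')/N$. For $x,x'\in\mathsf B$ and $\varphi\in L^2$ supported in $\mathsf B$,*
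$$\|\langle H_{n,m},\varphi\rangle\|_{L^p}\le C[\varphi]_\gamma,\qquad\|\langle H_{n,m}-H_{n',m'},\varphi\rangle\|_{L^p}\le C\Delta^{\gamma/2-\epsilon}[\varphi]_\gamma,\tag{7.1}$$
$$\|G_{n,m}(x)\|_{L^p}\le C,\qquad\|G_{n,m}(x)-G_{n',m'}(x')\|_{L^p}\le C\Big(\Delta+\frac{|x_N-x_N'|^2}N\Big)^{1/2-\epsilon}.\tag{7.2}$$

**Proof.** Assume $n'\le n$. Reverse time about $n$ and shift space by $x_N$. Then $Z_{0,n'-m'}(f,q_{m'}^{x_N'})$ becomes $Y_n(\pi,f(x_N+\cdot))$, with
$$\pi=(n-n'+m',\ m',\ x_N'-x_N).$$

For a suitable $A$, the pair $(n,f(x_N+\cdot))$ is a target at scale $n$ for all $x\in\mathsf B$. The growth bound comes from that on $h_0$. The lower bound on the mean follows from the local limit theorem, since $f\wedge1\ge(e^{h_0}\wedge1)_N$ and $e^{h_0}\wedge1$ has positive integral on some ball.

Consequently, when two parameter sets correspond to $k$-probes, Proposition 2.5 bounds the difference of their $F$'s. Corollary 2.4, with this target and the flat one, bounds the difference of their $G$'s pointwise by $C(k/N)^{1/2-\epsilon}$. As $\|\varphi\|_1\le C[\varphi]_\gamma$, pointwise bounds imply bounds of the form (7.1). We use this in two ways.

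First, let $m\ge2$ and $m^-=2\lfloor m/4\rfloor$. Both $(m,m,0)$ and $(m^-,m^-,0)$ are $m$-probes. Iterating $m\mapsto m^-$ down to $0$ and summing a geometric series proves the increment bounds for $n'=n$, $m'=0$ and $x'=x$. For $m\asymp N$, (2.2) bounds $F_{n,m}(x)$ and $G_{n,m}(x)$ in $L^p$. The first bounds in (7.1) and (7.2) then follow for all $m$.

Second, let $k=\max(n-n',|x_N-x_N'|^2)$, which is even; for (7.1), take $x'=x$. If $k=0$, there is nothing more to prove. If $k>t_0N/16$, the bounds just obtained suffice. Otherwise $(k,k,0)$ and $(n-n'+k,k,x_N'-x_N)$ are $k$-probes, which compares $(n,k,x)$ with $(n',k,x')$. The first step and the triangle inequality complete the proof. ∎

### 7.2. From test functions to Hölder norms

**Lemma 7.2.** *Let $D$ be a random function, integrable on $\mathsf B$. Suppose that $\|\langle D,\varphi\rangle\|_{L^p}\le\Theta[\varphi]_\gamma$ for all smooth $\varphi$ supported in $\mathsf B$. If $a>\gamma+2/p$, then*
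$$\mathbb E\|\chi D\|_{\mathcal C^{-a}}^p\le C\Theta^p.$$

**Proof.** For $u\le1$, we have $[\chi g_u^x]_\gamma\le Cu^{-\gamma/2}e^{-c\operatorname{dist}(x,\mathsf B)^2}$. Integrating in $x$ gives
$$\mathbb E\|g_u*(\chi D)\|_p^p\le C\Theta^pu^{-\gamma p/2}.$$
For $2u\le r\le4u$, Young's inequality gives $\|g_r*(\chi D)\|_\infty\le Cu^{-1/p}\|g_u*(\chi D)\|_p$. Now sum over dyadic $u$. The series $\sum_uu^{a/2-1/p-\gamma/2}$ converges. ∎

Given $0<\alpha<a/2\le1/2$, we apply this with $\gamma\in(2\alpha,a)$, $\epsilon=\gamma/2-\alpha$ and $p$ large. Each bound of the form (7.1) then becomes a bound in $L^p(\mathbb P;\mathcal C^{-a})$, with exponent $\alpha$.

### 7.3. Convergence at fixed regularisation

Let $\mathscr G^{(\delta)}_t=\mathscr H^{(\delta)}_t(h_0)-\mathscr H^{(\delta)}_t(\mathbf 0)$.

**Lemma 7.3.** *For $t\in I$ and $0<\delta\le t_0/32$, put $n=[Nt]$ and $m=n-[N(t-\delta)]$. Then*
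$$G_{n,m}(x)\xrightarrow{\ d\ }\mathscr G^{(\delta)}_t(x),\qquad\langle H_{n,m},\varphi\rangle\xrightarrow{\ d\ }\langle\mathscr H_t^{(\delta)}(h_0),\varphi\rangle.$$
*Each convergence holds jointly for finitely many $t$, $\delta$, $h_0$, and points $x\in\mathsf B$ or bounded $\varphi$ supported in $\mathsf B$.*

**Proof.** By the local limit theorem, $q_m^{x_N}-\frac4N(g_\delta^x)_N$ tends to zero in $\ell^1$, with uniform Gaussian tails. Approximate $e^{h_0}$ and $g_\delta^x$ by functions in $C_c$. The errors are bounded in $L^1(\mathbb P)$, uniformly in $N$, by the first moment formula and (3.1). The same holds for the SHF. Theorem A therefore gives, jointly,
$$Z_{0,n-m}(f,q_m^{x_N})\xrightarrow{\ d\ }\mathscr Z_{t-\delta}(e^{h_0},g^x_\delta).$$
By (2.2), the logarithms of the left side are bounded in $L^2$, uniformly in $N$ and $x\in\mathsf B$. So the limit is a.s. positive, the logarithms converge in law, and their means converge.

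For the spatial integrals, clip the logarithms to $[-R,R]$. All joint moments of the clipped integrals converge by dominated convergence. These variables are bounded, so their joint law converges. Removing the clipping costs $O(1/R)$ in $L^1$, both uniformly in $N$ and in the limit. ∎

### 7.4. Conclusion

**Proof of Theorem 1.1.** By Lemma 7.3 and Fatou's lemma, (7.1) passes to the continuum. Lemma 7.2 then gives, for $t,t'\in I$ and small $\delta,\delta'$,
$$\mathbb E\Big[\big\|\chi\big(\mathscr H^{(\delta)}_t(h_0)-\mathscr H^{(\delta')}_{t'}(h_0)\big)\big\|^p_{\mathcal C^{-a}}\Big]^{1/p}\le C\big(|t-t'|+\delta+\delta'\big)^\alpha,\tag{7.3}$$
together with a uniform bound on each of the two terms. These fields are integrable functions lying in $\mathcal C^{-a'}$ for $a'<a$. They thus belong to the separable closure of $C_c^\infty$ in $\mathcal C^{-a}$.

Taking $t=t'$ shows that $\chi\mathscr H^{(\delta)}_t(h_0)$ is Cauchy in $L^p(\mathbb P;\mathcal C^{-a})$. The limits for different $\chi$ are consistent, and they define an SHF-measurable distribution $\mathscr H_t(h_0)$. Letting $\delta'\downarrow0$ proves item 2.

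Now let $\delta,\delta'\downarrow0$ in (7.3) with $t\ne t'$. Since $p$ and $\alpha<a/2$ are arbitrary, Kolmogorov's criterion provides a version satisfying item 1.

For item 3, choose $\alpha<\alpha'<a'/2<a/2$. The bounds (7.1) with $m=m'=0$ extend to all times by linear interpolation. By Lemma 7.2 and Kolmogorov's criterion, the norm of $\chi\mathcal H^{(N)}(h_0)$ in $C^{\alpha'}(I;\mathcal C^{-a'})$ has moments bounded in $N$. On distributions supported in $\mathsf B$, this space embeds compactly into $C^\alpha(I;\mathcal C^{-a})$. So the laws are tight.

It remains to identify the limit. Fix finitely many times, initial conditions and test functions, and take $n,m$ as in Lemma 7.3. By (7.1),
$$\limsup_{N\to\infty}\big\|\langle\mathcal H^{(N)}_t(h_0)-H_{n,m},\varphi\rangle\big\|_{L^2}\le C\delta^{1/4}.$$
Let $N\to\infty$ using Lemma 7.3, and then $\delta\downarrow0$ using item 2. The variables $\langle\mathcal H_t^{(N)}(h_0),\varphi\rangle$ converge jointly in law to $\langle\mathscr H_t(h_0),\varphi\rangle$. These joint laws determine the law of the process, so item 3 follows. ∎

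**Proof of Theorem 1.2.** Passing to the limit in (7.2) gives
$$\big\|\mathscr G^{(\delta)}_t(x)-\mathscr G^{(\delta')}_{t'}(x')\big\|_{L^p}\le C\big(|t-t'|+|x-x'|^2+\delta+\delta'\big)^{1/2-\epsilon}.$$
So $\mathscr G^{(\delta)}_t(x)$ converges in $L^p$ to some $\mathscr G_t(x)$, locally uniformly in $(t,x)$. The limit obeys the same bound with $\delta=\delta'=0$. Kolmogorov's criterion gives a version with the stated Hölder exponents.

Testing $\mathscr H_t^{(\delta)}(h_0)=\mathscr H_t^{(\delta)}(\mathbf 0)+\mathscr G_t^{(\delta)}$ against countably many functions and letting $\delta\downarrow0$ proves the identity at rational times. Continuity extends it to all $t>0$. ∎
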